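\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
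\newcommand{\age}{\operatorname{age}}
\newcommand{\mld}{\operatorname{mld}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Disc}{\operatorname{Disc}}

\title{Kronecker indices of orbifold rational curves and a characterization of weighted projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
To a rational curve on an $n$-dimensional projective orbifold we attach rational numbers, its \emph{Kronecker indices}, which generalize the minimal indices of a matrix pencil. For a curve of minimal degree the total index is at most $n+1$. We prove that this bound is attained if and only if the orbifold is a finite quotient of a weighted projective space. This settles a conjecture of Li and Zhou. As a consequence, we prove Shokurov's conjectural characterization of smooth points by minimal log discrepancies for quasi-homogeneous singularities which have only quotient singularities away from the vertex.
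\end{abstract}

\tableofcontents

\section{Introduction}

The method of this paper has an analogue in the invariant theory of Lie algebras. Bolsinov, Izosimov and Kozlov \cite{BIK} restrict the matrix of a representation to a generic line and study the minimal indices of the resulting pencil. These indices bound the degrees of polynomial solutions of the pencil, and hence the degrees of invariants. If the bound for the sum is attained, then it is attained for each index, the invariants are independent in codimension one, and they freely generate the algebra of invariants. So the indices along a single curve can detect that a graded algebra is polynomial.

Here we apply similar indices to a question in birational geometry. By a theorem of Cho, Miyaoka and Shepherd-Barron \cite{CMS} (see also \cite{Keb}), which extends Mori's theorem \cite{Mori}, an $n$-dimensional Fano manifold on which every rational curve has anticanonical degree at least $n+1$ is a projective space. Li and Zhou \cite{LZ25} proposed the following orbifold version. Let $\cY$ be an $n$-dimensional Fano orbifold. For a non-constant morphism $f\colon\PP(1,\ell)\to\cY$, let $g$ be the image of the generator of the stabilizer $\mu_\ell$ of the orbifold point, and put
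\begin{equation}\label{eq:d}
d(f)=-K_\cY\cdot f+\age(g^{-1}).
\end{equation}
Their conjecture says that if $d(f)\ge n+1$ for all $f$, then $\cY$ is a finite quotient of a weighted projective space. They obtained this conclusion under the stronger assumption that $T\cY$ is ample. They also showed that the conjecture would imply the equality case of Shokurov's conjecture \cite{Sho} on minimal log discrepancies for isolated Fano cone singularities.

Our argument runs as follows. A rational curve on $\cY$ gives a polynomial curve on the affine cone $X$ over $\cY$. Vector fields along this curve have a minimal basis, whose degrees are the Kronecker indices $e_1,\dots,e_{n+1}$, and $d(f)=\sum\lceil e_i\rceil$. For a curve of minimal degree this sum is at most $n+1$, and equality forces $0<e_i\le1$ for each index of a generic deformation (Theorem~\ref{thm1}). The velocities of the deformed curves then form a multivalued vector field on $X$. The bound on the individual indices forces all its branches to be constant in the minimal basis, so that no two branches can meet along a divisor (Theorem~\ref{thm2}). The flow of this field moves the vertex of $X$, and this proves the conjecture (Theorem~\ref{thm3} and Corollary~\ref{cor:LZ}). We do not use the theorem of \cite{CMS}, which is recovered as a special case. In the last Section~\ref{S:cones} we deduce that a quasi-homogeneous $\Q$-Gorenstein singularity of dimension $N$, with only quotient singularities away from the vertex, is smooth as soon as its minimal log discrepancy exceeds $N-1$. We also show that a normal isolated quasi-homogeneous singularity whose link is the standard contact sphere is smooth.

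We work over $\C$. The letter $k$ denotes an algebraically closed field containing $\C$.

\section{Canonical form of a bundle on a weighted projective line}\label{S:form}

In this section we recall the normal form of a vector bundle on $\PP(1,\ell)$ and draw two consequences from it.

Grade $k[s,t]$ by $\deg s=1$, $\deg t=\ell$, and let $\PP(1,\ell)=[(\A^2\setminus0)/\Gm]$. We write $\infty$ for the point $s=0$, whose stabilizer is $\mu_\ell$. Its complement is identified with the affine line $s=1$. A vector bundle $\cE$ on $\PP(1,\ell)$ is the same as an equivariant bundle on $\A^2\setminus0$, and homogeneous sections of degree $j$ are sections of $\cE(j)$.

\begin{theorem}[Normal form, cf.\ \cite{MT}]\label{T:form}
The sections of $\cE$ over $\A^2\setminus0$ form a free $k[s,t]$-module with a homogeneous basis $\xi_1,\dots,\xi_N$. If $\deg\xi_i=-\ell e_i$, then $\cE\cong\bigoplus\cO(\ell e_i)$, and the numbers $e_i$ are unique up to order.
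\end{theorem}

\begin{proof}
This module is graded and reflexive over a polynomial ring in two variables, so it is free. The degrees of a homogeneous basis are determined by the Hilbert series.
\end{proof}

\begin{definition}
We call $e_1,\dots,e_N\in\frac1\ell\mathbb Z$ the \emph{Kronecker indices} of $\cE$, and $d(\cE)=\sum\lceil e_i\rceil$ its \emph{total index}.
\end{definition}

\begin{example}\label{ex:pencil}
Let $\ell=1$. A pencil of matrices defines a map $\cO(-1)^a\to\cO^b$. Its kernel has indices $-\mathsf h_i$, and its cokernel modulo torsion has indices $\mathsf v_i-1$, where $\mathsf h_i$ and $\mathsf v_i$ are the horizontal and vertical indices of the pencil in the sense of \cite{BIK}.
\end{example}

\begin{proposition}\label{P:sections}
The sections of $\cE$ vanishing at $\infty$ are the sums $\sum p_i(t)\xi_i$ with polynomials $p_i$ of degree less than $e_i$. If these sections span the fibre at $t=0$, then all $e_i$ are positive. Furthermore, $d(\cE)=\chi(\cE(-1))$.
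\end{proposition}

\begin{proof}
A form of degree $\ell e_i$ is divisible by $s$ exactly when its degree in $t$ is less than $e_i$. This gives the first two statements. The direct image of $\cO(\ell e_i-1)$ on $\PP^1$ has degree $\lceil e_i\rceil-1$, which gives the third.
\end{proof}

The next statement extends the lower bound for the degree of a polynomial solution of a pencil to multivalued solutions.

\begin{proposition}\label{P:multi}
Assume that $e_i\le1$ for all $i$. Let $\eta_j=\sum_ic_{ji}\xi_i$, $j=1,\dots,m$, where the $c_{ji}$ are algebraic over $k(t)$. Suppose that for each $l$ the $l$-th elementary symmetric function of $\eta_1,\dots,\eta_m$ is the restriction to $s=1$ of a homogeneous section of $\Sym^l\cE$ of degree $-l\ell$. Then $c_{ji}\in k$, and $c_{ji}=0$ whenever $e_i<1$.
\end{proposition}

\begin{proof}
Fix $i$. The $l$-th elementary symmetric function of $c_{1i},\dots,c_{mi}$ is the coefficient of $\xi_i^l$ in the given section. So it comes from a form in $s,t$ of degree $l\ell(e_i-1)$. This form is constant if $e_i=1$ and zero if $e_i<1$. Hence the $c_{ji}$ are the roots of a monic polynomial over $k$, whose other coefficients all vanish if $e_i<1$.
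\end{proof}

\section{Kronecker indices of rational curves on orbifolds}\label{S:def}

In this section we pass from an orbifold to its cone and define the indices of a curve.

An \emph{orbifold} is a smooth, separated, irreducible Deligne--Mumford stack of finite type with trivial generic stabilizer. \'Etale locally on its coarse space it has the form $[U/G]$, with $U$ smooth and $G$ finite. For a prime divisor $D$ of the coarse space, let $m(D)$ be the ramification index of $U\to U/G$ over $D$. We will use the following standard fact.

\begin{lemma}\label{L:lift}
Consider a finite surjective morphism from a regular irreducible scheme $Z$ to the coarse space of an orbifold. Suppose that its ramification index along every divisor lying over a prime divisor $D$ equals $m(D)$. Then it lifts to a finite \'etale morphism to the orbifold. The same holds after a regular base change, such as a completion.
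\end{lemma}

\begin{proof}
By Abhyankar's lemma, the normalization of $Z\times_{U/G}U$ is unramified in codimension one over both $Z$ and $U$. By purity of the branch locus it is \'etale over both.
\end{proof}

From now on $\cY$ is a proper orbifold of dimension $n\ge1$, and $\cL$ is a line bundle on $\cY$ some power of which descends to an ample bundle on the coarse space. We call such $\cY$ \emph{projective}. Put
\[
A=\bigoplus_{j\ge0}H^0(\cY,\cL^j),\qquad X=\Spec A,\qquad N=\dim X=n+1 .
\]
Then $X$ is a normal cone. Denote its vertex by $o$ and its function field by $F$, and fix homogeneous generators $x_1,\dots,x_r$ of $A$ of positive degrees. Let $\cX$ be the complement of the zero section in $\cL^{-1}$. This is an orbifold with coarse space $X\setminus o$, and $\cY=[\cX/\Gm]$.

\begin{definition}
A \emph{rational curve} on $\cY$ is a non-constant morphism $f\colon\PP(1,\ell)\to\cY$. Its \emph{degree} is the number $\delta>0$ such that $f^*\cL\cong\cO(\ell\delta)$.
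\end{definition}

A choice of this isomorphism lifts $f$ to a morphism
\[
\varphi\colon\A^2\setminus0\to\cX,\qquad \varphi(\lambda s,\lambda^\ell t)=\lambda^{\ell\delta}\varphi(s,t).
\]
Restricting to $s=1$, we get a homomorphism
\[
\gamma\colon A\to k[t],\qquad \gamma(a)=\sum_ja_jt^j .
\]
For homogeneous $a$ we have $\deg\gamma(a)\le\delta\deg a$, and the coefficient of $t^{\delta\deg a}$ is $a(y)$, where $y\in X\setminus o$ is the image of $\varphi(0,1)$. In particular,
\begin{equation}\label{eq:deg}
\delta=\max_i\frac{\deg\gamma(x_i)}{\deg x_i}.
\end{equation}
Any non-constant morphism $\gamma\colon\A^1_k\to X$ will be called a \emph{polynomial curve}. We define its \emph{degree} by \eqref{eq:deg} and its \emph{leading point} $y$ by the coefficients of $t^{\delta\deg a}$. We call $\gamma$ \emph{liftable} if it factors through $\cX$. A liftable curve does not meet $o$.

\begin{proposition}\label{P:min}
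The liftable curves are exactly the polynomial curves which come from rational curves on $\cY$. If $\cY$ has a rational curve, then it has one of minimal degree, and this degree does not depend on $k$.
\end{proposition}

\begin{proof}
A lift of $\gamma$ is a morphism $\A^1\to\cY$ together with a trivialization of the pull-back of $\cL$. Since $\cY$ is proper, the morphism extends to a root stack of $\PP^1$ at infinity, that is, to some $\PP(1,\ell)$. The trivialization is given by a constant multiple of a power of $s$. This proves the first statement. By \eqref{eq:deg}, the degrees form a discrete set. Finally, a liftable curve over $k$ is defined, together with its lift, over a finitely generated $\C$-algebra. So it specializes to a liftable curve of the same degree over $\C$.
\end{proof}

\begin{definition}
The \emph{Kronecker indices} $e_1,\dots,e_N$ and the \emph{total index} $d(f)$ of a rational curve $f$ are those of the bundle $\cT=\varphi^*T\cX$ on $\PP(1,\ell)$.
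\end{definition}

\begin{example}
Let $X$ be a cone defined by quadratic equations with Jacobian matrix $J$, and let $\gamma(t)=a+tb$ be a line whose projectivization avoids the singular locus. Then $J(\gamma(t))$ is a pencil, and the vector fields along $\gamma$ are its polynomial solutions. By Example~\ref{ex:pencil}, $e_i=2-\mathsf h_i$.
\end{example}

\section{Interpretation of the Kronecker indices}\label{S:interp}

In this section we identify the total index with the number \eqref{eq:d} and relate it to deformations.

\begin{proposition}\label{P:total}
We have $d(f)=\chi\bigl(f^*T\cY\otimes\cO(-1)\bigr)=-K_\cY\cdot f+\age(g^{-1})$.
\end{proposition}

\begin{proof}
The Euler field gives an exact sequence $0\to\cO\to\cT\to f^*T\cY\to0$. Since $\chi(\cO(-1))=0$, the first equality follows from Proposition~\ref{P:sections}. Taking determinants, we get $\sum e_i=-K_\cY\cdot f$. The eigenvalues of $g$ on the fibre of $\cT$ at $\infty$ are $\exp(2\pi\sqrt{-1}\,e_i)$, so $\sum(\lceil e_i\rceil-e_i)=\age(g^{-1})$.
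\end{proof}

Fix a rational curve $f$ over $\C$, of degree $\delta$ and with leading point $y$. Let $H$ be the affine variety of all polynomial curves with this degree and this leading point. The coefficients $a_j$ are functions on $H$. The substitutions $(s,t)\mapsto(s,t+cs^\ell)$ and $(s,t)\mapsto(\lambda s,t)$ act on $H$. We call them \emph{translations} and \emph{scalings}. They define a derivation $\partial$ and a grading of $\C[H]$:
\begin{equation}\label{eq:partial}
\partial a_j=(j+1)a_{j+1},\qquad \deg a_j=\deg a-j/\delta .
\end{equation}
These degrees are non-negative, and the coefficients of degree zero are the constants $a(y)$.

\begin{proposition}\label{P:family}
There is an irreducible closed subvariety $W\subset H$ with the following properties.
\begin{enumerate}
\item $W$ is stable under translations and scalings, and $\dim W\ge d(f)$.
\item All curves in a dense open subset of $W$ are liftable. The generic curve $\gamma$ of $W$, taken over $k=\overline{\C(W)}$, comes from a rational curve with total index $d(f)$.
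\item For every $\C$-derivation $\theta$ of $k$, the vector field $a\mapsto\sum_j\theta(a_j)t^j$ along the generic curve comes from a section of its bundle $\cT$ which vanishes at $\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cM$ be the stack of morphisms $f'\colon\PP(1,\ell)\to\cY$ of degree $\delta$, equipped with an isomorphism $f'|_\infty\cong f|_\infty$. It is a Deligne--Mumford stack locally of finite type \cite{Ols}. Its deformations and obstructions are given by $H^0$ and $H^1$ of $f'^*T\cY\otimes\cO(-1)$. Hence some irreducible component $\cM_0$ through $f$ has dimension at least $d(f)$, see \cite[Section 2]{LZ25}. The total index is constant on $\cM_0$, being an Euler characteristic.

The isomorphism at $\infty$ singles out a lift $\varphi'$ of $f'$ which agrees with $\varphi$ on $s=0$. So we have a morphism $\cM_0\to H$, and the tangent vectors to $\cM_0$ are sections of $\varphi'^*T\cX$ vanishing at $\infty$. This morphism has no fibres of positive dimension. Indeed, along a smooth curve in a fibre, each point $\varphi'(1,t)$ has constant image in $X$. Since $\cX\to X$ is quasi-finite, the corresponding section of $\varphi'^*T\cX$ vanishes for all $t$, so the curve has zero tangent vector in $\cM$ everywhere.

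Let $W$ be the closure of the image of $\cM_0$. Translations and scalings form connected groups which fix the line $s=0$ pointwise, so they preserve $\cM_0$ and $W$. This proves the first two statements. The generic curve comes from a $k$-point of $\cM_0$. Applying $\theta$ to this point gives a tangent vector to $\cM_0$, which proves the third.
\end{proof}

\section{Curves of minimal degree and weighted projective spaces}\label{S:main}

We now come to the main results. Throughout this section $f$ is a rational curve of minimal degree $\delta$, and $W$ is the family given by Proposition~\ref{P:family}. Let $\ev\colon W\to X$ be the map $\gamma\mapsto\gamma(0)$.

\begin{theorem}[Bounds for the indices of a minimal curve]\label{thm1}
The morphism $\ev$ is finite, and $d(f)\le n+1$. If $d(f)=n+1$, then $\ev$ is surjective, and the indices of the generic curve of $W$ satisfy
\[
0<e_i\le1,\qquad i=1,\dots,n+1 .
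\]
\end{theorem}

\begin{remark}
The existence of a curve with $d(f)\le n+1$ on a Fano orbifold is proved in \cite{LZ25}, building on \cite{Mori,CT}. What we need below is the finiteness of $\ev$ and the bound for each individual index.
\end{remark}

The proof rests on the following lemma. Its first part is a form of the purity lemma of \cite{AV}, and its second part is a form of Mori's bend-and-break. Let $\KK=\bigcup_mk((\eps^{1/m}))$ be the field of Puiseux series, with valuation $\val$, valuation ring $R$ and maximal ideal $\mathfrak m$.

\begin{lemma}\label{L:limit}
Let $\gamma\colon A\to R[t]$ be a curve which is liftable over $\KK$, and let $\bar\gamma\colon A\to k[t]$ be its reduction.
\begin{enumerate}
\item If $\bar\gamma$ does not meet $o$, then $\gamma$ lifts to a morphism $\A^1_R\to\cX$.
\item If $\bar\gamma$ has degree $\delta$ and leading point $y$, and $\bar\gamma(t_0)=o$, then $\bar\gamma(a)=a(y)(t-t_0)^{\delta\deg a}$ for all homogeneous $a$.
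\end{enumerate}
\end{lemma}

\begin{proof}
1. Replacing $\eps$ by a root, we may assume that $\gamma$ is a morphism from the regular scheme $S=\Spec k[[\eps]][t]$ to $X\setminus o$, with a lift over $\eps\ne0$. In a chart $[U/G]$, this lift is a $G$-torsor with an equivariant map to $U$. By Abhyankar's lemma, the torsor becomes unramified along $\eps=0$ after we extract a further root of $\eps$. By purity, it then extends to a torsor over the corresponding chart of $S$. The map to $U$ extends too, because $U$ is finite over $U/G$. These extensions are unique, so they glue.

2. We may take $t_0=0$. Put $\mu=\min_i\ord_0\bar\gamma(x_i)/\deg x_i$, so that $0<\mu\le\delta$. If $\mu=\delta$, then every $\bar\gamma(x_i)$ is a multiple of $t^{\delta\deg x_i}$, as claimed. Assume that $\mu<\delta$. We will construct a liftable curve of degree at most $\mu$, which contradicts the minimality of $\delta$.

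For $c\in\mathfrak m$ write $\gamma(x_i)(c+\tau)=\sum_j\gamma_{ij}(c)\tau^j$, and define
\[
h_c(\rho)=\min_{i,j}\frac{\val\gamma_{ij}(c)+j\rho}{\deg x_i},\qquad\rho\ge0 .
\]
This function is concave and piecewise linear, with $h_c(0)=0$ and initial slope $\mu$. It is eventually constant, because $\gamma(c)\ne o$. Let $\rho(c)>0$ be the point where it becomes constant, and let $h$ be its final value. The curve
\[
\gamma_c(x_i)(\tau)=\eps^{-h\deg x_i}\,\gamma(x_i)\bigl(c+\eps^{\rho(c)}\tau\bigr)
\]
has coefficients in $R$ and is liftable over $\KK$. The degree of its reduction $\bar\gamma_c$ is the slope of $h_c$ just to the left of $\rho(c)$, so it lies in $(0,\mu]$.

The non-zero polynomials $\gamma(x_i)$ have finitely many roots in $\mathfrak m$, and at least one since $\bar\gamma(0)=o$. Among these roots choose $c$ with the largest $\rho(c)$. Suppose that $\bar\gamma_c(\tau_0)=o$ for some $\tau_0\in k$. Take $i$ with $\bar\gamma_c(x_i)\neq0$. Then $\gamma_c(x_i)$ has a root $\tau'\in R$ reducing to $\tau_0$, and $c'=c+\eps^{\rho(c)}\tau'\in\mathfrak m$ is a root of $\gamma(x_i)$. The slope of $h_{c'}$ just to the right of $\rho(c)$ equals $\min_i\ord_{\tau_0}\bar\gamma_c(x_i)/\deg x_i$, which is positive. So $\rho(c')>\rho(c)$, contrary to the choice of $c$. Hence $\bar\gamma_c$ does not meet $o$, and it is liftable by the first part.
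\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Every closed point of $W$ is the reduction of an $R$-point of $W$ which is liftable over $\KK$. So, by Lemma~\ref{L:limit}, the only curve in $\ev^{-1}(o)$ is $a\mapsto a(y)t^{\delta\deg a}$. This is the point where all coefficients of positive degree \eqref{eq:partial} vanish. By the graded Nakayama lemma, $\C[W]$ is finite over $A$. Therefore $d(f)\le\dim W\le n+1$.

If $d(f)=n+1$, then $\ev$ is surjective, and $\C(W)$ is a finite extension of $F$. The point $\gamma(0)$ of the generic curve is then the generic point of $X$, and the derivations $a\mapsto\theta(a_0)$ span the tangent space there. By Propositions~\ref{P:family} and~\ref{P:sections}, all $e_i$ are positive. The $n+1$ positive integers $\lceil e_i\rceil$ add up to $n+1$, so each of them equals $1$.
\end{proof}

We now study the case of equality. We identify $a\in A$ with $a_0\in\C[W]$. By \eqref{eq:partial}, the derivation $\partial$ has degree $-1/\delta$, and it sends $a$ to the velocity $a_1$. We regard it as a multivalued vector field on $X$.

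\begin{theorem}[On the set where the branches meet]\label{thm2}
Assume that $n\ge2$ and $d(f)=n+1$. Let $\cW$ be the normalization of $\cX$ in the field $\C(W)$. Then $\cW\to\cX$ is \'etale, and $\partial$ is a regular vector field on $\cW$.
\end{theorem}

\begin{proof}
Let $\widehat F$ be the Galois closure of $\C(W)$ over $F$. Each $F$-embedding of $\C(W)$ into $\widehat F$ turns $\partial|_F$ into a derivation $F\to\widehat F$. We call these derivations $\partial_1,\dots,\partial_m$ the \emph{branches}. A derivation of $F$ extends uniquely to $\widehat F$, and $\C(W)$ is generated by the elements $\partial^ja$. Hence different embeddings give different branches, and the Galois group permutes the branches faithfully.

Let $P_l$ be the $l$-th elementary symmetric function of the branches, and put
\[
\Disc=\prod_{i\ne j}(\partial_i-\partial_j).
\]
These are Galois invariant, so they are rational symmetric tensor fields on $X$. Each of them is homogeneous, of degree $-1/\delta$ times its order.

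\smallskip
\emph{Step 1. The branches have no poles on $\cX$.}
Let $U\to\cX$ be \'etale, with $U$ irreducible, and let $D_U\subset U$ be a prime divisor. Embed an algebraic closure of $\C(U)$ into a field $\KK$ of Puiseux series so that $\val$ induces the valuation of $D_U$. A branch $\partial_j$ then corresponds to an $F$-embedding of $\C(W)$ into $\KK$. It maps $\C[W]$ into $R$, because $\C[W]$ is integral over $A$. So the generic curve of $W$ becomes a curve $\gamma$ over $R$.

Its reduction $\bar\gamma$ has degree $\delta$ and leading point $y$, and $\bar\gamma(0)$ is the generic point of a divisor in $X$. This divisor has dimension $n\ge2$, so it is not contained in the closure of the $\Gm$-orbit of $y$. By the second part of Lemma~\ref{L:limit}, $\bar\gamma$ does not meet $o$. By the first part, $\gamma$ lifts to $\A^1_R\to\cX$. Since $\cX$ is separated, the value of this lift at $t=0$ is the $R$-point given by $U$. Its velocity at $t=0$ is $\partial_j$. Thus the components of $\partial_j$ in a local frame of $TU$ lie in $R$.

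It follows that $P_l$ and $\Disc$ are regular in codimension one, and hence regular on $\cX$.

\smallskip
\emph{Step 2. The tensor $\Disc$ has no zeros on the generic curve.}
Let $\varphi\colon\A^2\setminus0\to\cX$ correspond to the generic curve $\gamma$, over $k=\overline{\C(W)}$. The section $\varphi^*P_l$ of $\Sym^l\cT$ is homogeneous of degree $(\ell\delta)(-l/\delta)=-l\ell$. Extend the embedding $\gamma\colon F\to k(t)$ to $\widehat F$. The branches then become pairwise different multivalued sections $\eta_1,\dots,\eta_m$ of $\cT$. By Theorem~\ref{thm1}, Proposition~\ref{P:multi} applies to them. So each $\eta_j$ is a linear combination, with coefficients in $k$, of the basis vectors $\xi_i$ with $e_i=1$.

Therefore each difference $\eta_i-\eta_j$ with $i\ne j$ is a homogeneous section of degree $-\ell$ which vanishes nowhere on $\A^2\setminus0$. The product of these differences has the same degree as $\varphi^*\Disc$ and agrees with it on $s=1$. So the two are equal, and $\varphi^*\Disc$ vanishes nowhere. In particular, $\Disc$ does not vanish at $y$.

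\smallskip
\emph{Step 3. The tensor $\Disc$ does not vanish along a divisor.}
Suppose that it does, and let $D$ be the closure of this divisor in $X$. Then $D$ is a cone, and $y\notin D$ by Step 2. Take a homogeneous $a\in A$ which vanishes on $D$ and has $a(y)\ne0$. On every curve of $W$, the polynomial $\gamma(a)$ has leading coefficient $a(y)$. So no curve of $W$ is contained in $D$.

Since $\ev$ is finite and surjective, $\ev^{-1}(D)$ has a component $Z$ of codimension one in $W$. By the above, $Z$ is not stable under translations, so its translates are dense in $W$. This means that the generic curve meets $D$, which contradicts Step 2.

\smallskip
\emph{Step 4. There is no ramification.}
Suppose that the compositum of $\widehat F$ and $\C(U)$ is ramified over $D_U$, and let $\sigma$ be a non-trivial element of an inertia group. Then $\sigma$ sends some branch $\partial_i$ to a different branch $\partial_j$. By Step 1, the components of all branches in a frame of $TU$ lie in the valuation ring. As $\sigma$ acts trivially on the residue field, $\partial_i-\partial_j$ vanishes modulo the maximal ideal. Hence $\Disc$ vanishes along $D_U$, which contradicts Step 3.

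So $\cW\to\cX$ is \'etale in codimension one, and by purity it is \'etale. Then $T\cW$ is the pull-back of $T\cX$, and $\partial$ is regular by Step 1.
\end{proof}

\begin{theorem}[Characterization of weighted projective spaces]\label{thm3}
Let $\cY$ be an $n$-dimensional projective orbifold which has a rational curve. Then the following conditions are equivalent:
\begin{enumerate}
\item Every rational curve $f$ on $\cY$ has $d(f)\ge n+1$.
\item Some rational curve $f$ of minimal degree has $d(f)=n+1$.
\item $\cY\cong[\PP(w_0,\dots,w_n)/\Gamma]$, where $\Gamma$ is a finite group acting on a weighted projective stack.
\end{enumerate}
If they hold and $n\ge2$, then $\cX\cong[(\C^{n+1}\setminus0)/G]$ and $X\cong\C^{n+1}/G$ for a finite linear group $G$.
\end{theorem}

\begin{remark}
For manifolds, the implication $1\Rightarrow3$ is the theorem of \cite{CMS}. If $T\cY$ is ample, then all indices of $f^*T\cY$ are positive, and one of them exceeds $1$ because $df\colon\cO(\ell+1)\to f^*T\cY$ is non-zero. So Condition 1 holds, and we recover the orbifold version of Mori's theorem from \cite{LZ25}. The use of a vector field of negative degree on a cone to recognize projective space goes back to Wahl \cite{Wahl}.
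\end{remark}

\begin{proof}[Proof of Theorem \ref{thm3}]
The implication $1\Rightarrow2$ follows from Theorem~\ref{thm1}. To prove $3\Rightarrow1$, note that $\PP(1,\ell)$ is simply connected, so $f$ lifts to $\PP(w_0,\dots,w_n)$. If $\cO(1)$ has degree $\delta'>0$ on the lift, then the Euler sequence gives $d(f)=\sum\lceil\delta'w_i\rceil\ge n+1$.

It remains to prove $2\Rightarrow3$. If $n=1$, then $-K_\cY$ has positive degree by the Riemann--Hurwitz formula, and Condition 3 holds by the uniformization of orbifold curves \cite{BN}. Assume that $n\ge2$.

\smallskip
\emph{Moving the vertex.}
Let $\widetilde W$ be the normalization of $W$. It is a cone whose vertex $\tilde o$ is the only point over $o$, and $\widetilde W\setminus\tilde o$ is the coarse space of $\cW$. By Theorem~\ref{thm2}, $\cW$ is an orbifold and $\partial$ is a vector field on it. In a chart, $\partial$ is invariant under the local group, so it is tangent to the fixed loci. Hence the translations of $\widetilde W$ preserve every divisor with multiplicity $m(D)>1$.

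Take a homogeneous $a$ of positive degree with $a(y)\ne0$, and put $j=\delta\deg a$. The function $a_{j-1}$ has positive degree, so it vanishes at $\tilde o$, while $\partial a_{j-1}=j\,a(y)$ is a non-zero constant. So a translation takes $\tilde o$ to a point of $\widetilde W\setminus\tilde o$. We carry a formal orbifold chart at that point back to $\tilde o$ and project it to $X$. This gives a finite extension
\[
\widehat\cO_{X,o}\subset B=\C[[z_1,\dots,z_N]] .
\]
Since $\cW\to\cX$ is \'etale, the ramification index of this extension over each divisor $D$ is $m(D)$. By Lemma~\ref{L:lift}, the punctured spectrum of $B$ is a finite \'etale cover of $\cX\times_X\Spec\widehat\cO_{X,o}$. It is simply connected by purity, so the cover is Galois. Thus $\widehat\cO_{X,o}=B^G$ for a finite group $G$.

\smallskip
\emph{Recovering the grading.}
The Euler field of $\cX$ lifts to a derivation $E$ of $B$ which commutes with $G$. It preserves the ideal generated by $x_1,\dots,x_r$, and hence also its radical, the maximal ideal of $B$. So $E$ has a Jordan decomposition, computed modulo powers of this ideal. The nilpotent part is a derivation which vanishes on $\widehat\cO_{X,o}=\prod A_j$. As $B$ is algebraic over this ring, the nilpotent part is zero.

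We may therefore choose $z_1,\dots,z_N$ to be eigenvectors of $E$ spanning a $G$-stable subspace. The product $\prod_{g\in G}gz_i$ is a homogeneous element of $A$ of positive degree, so the eigenvalue of $z_i$ is a positive rational number. The eigenvectors of $E$ span $\C[z_1,\dots,z_N]$ in $B$, and they span $A$ in $B^G$. Hence $A=\C[z_1,\dots,z_N]^G$.

All branch divisors of $\C^N\to X$, and all divisors with $m(D)>1$, are cones and so pass through $o$. Thus the ramification indices of this map are the numbers $m(D)$, and Lemma~\ref{L:lift} gives $\cX\cong[(\C^N\setminus0)/G]$. Let $T\subset\mathrm{GL}_N$ be the one-dimensional torus generated by $E$. It commutes with $G$ and has positive weights $w_0,\dots,w_n$, and $GT/G$ is the group $\Gm$ acting on $\cX$. So
\[
\cY\cong[(\C^N\setminus0)/GT]\cong[\PP(w_0,\dots,w_n)/\Gamma],\qquad\Gamma=GT/T . \qedhere
\]
\end{proof}

Recall that $\cY$ is \emph{Fano} if $-K_\cY$ is ample. Every Fano orbifold admits a non-constant morphism from some $\PP(1,\ell)$. This is proved in \cite[Section 2]{LZ25} by reduction modulo $p$, see also \cite{CT}. Combining this with Theorem~\ref{thm3} and Proposition~\ref{P:total}, we obtain the conjecture of Li and Zhou.

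\begin{corollary}\label{cor:LZ}
Let $\cY$ be an $n$-dimensional Fano orbifold. Suppose that $-K_\cY\cdot f+\age(g^{-1})\ge n+1$ for every non-constant representable morphism $f\colon\PP(1,\ell)\to\cY$. Then $\cY$ is a finite quotient of a weighted projective space.
\end{corollary}

\begin{proof}
Every rational curve factors through a representable one with the same Kronecker indices. So Condition 1 of Theorem~\ref{thm3} holds.
\end{proof}

\section{Kronecker indices and quasi-homogeneous singularities}\label{S:cones}

In this section we apply Theorem~\ref{thm3} to singularities. By a \emph{cone} we mean a normal variety $X=\Spec A$ of dimension $N\ge2$, where $A$ is non-negatively graded and $A_0=\C$. We may assume that $\Gm$ acts effectively. If $X\setminus o$ has only quotient singularities, then it is the coarse space of a unique orbifold $\cX$ with all $m(D)=1$, see \cite{Vis}. Then $\cY=[\cX/\Gm]$ is a projective orbifold, and we are in the setting of Section~\ref{S:def}.

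\subsection{Minimal log discrepancies}

Suppose that $K_X$ is $\Q$-Cartier. The \emph{minimal log discrepancy} $\mld(o,X)$ is the infimum of the log discrepancies of divisors with centre $o$. Shokurov \cite{Sho} conjectured that at any point of an $N$-dimensional variety this number is at most $N$, and that it exceeds $N-1$ only at smooth points.

\begin{theorem}[Shokurov's conjecture for cones]\label{thm4}
Let $X$ be a cone of dimension $N$ such that $K_X$ is $\Q$-Cartier and $X\setminus o$ has only quotient singularities. Then $\mld(o,X)\le N$. If $\mld(o,X)>N-1$, then $X\cong\C^N$.
\end{theorem}

\begin{remark}
For isolated Fano cone singularities, the inequality $\mld(o,X)\le N$ is the main theorem of \cite{LZ25}, where the case of equality was left open. The comparison between $\mld(o,X)$ and $d(f)$ in the proof below is taken from that paper. We repeat it because our singularities need not be isolated.
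\end{remark}

\begin{proof}[Proof of Theorem \ref{thm4}]
The case of surfaces is classical, so let $N\ge3$. Some pluricanonical sheaf of $X$ has a homogeneous generator, so $-K_\cY\sim_\Q\kappa\cL$ for a rational number $\kappa$. Take a chart of $\cY$ with coordinates $z_1,\dots,z_n$ and a local generator $u$ of $\cL$. Up to a unit, the generator pulls back to a power of
\[
u^{\kappa}\,\frac{du}u\wedge dz_1\wedge\dots\wedge dz_n .
\]
So the monomial valuation with $\nu(u)>0$ and $\nu(z_j)\ge0$ restricts to a valuation of $F$ with centre $o$ and log discrepancy $\kappa\nu(u)+\sum\nu(z_j)$, cf.\ \cite[Proposition 5.20]{KM}. If $\kappa\le0$, then $\mld(o,X)\le0$ and there is nothing to prove. Otherwise $\cY$ is Fano, and it has a rational curve $f$ of minimal degree $\delta$.

Let $c_1,\dots,c_n$ be the indices of $f^*T\cY$. Then $\sum c_j=\kappa\delta$ and $\sum\lceil c_j\rceil=d(f)$. Centre the chart at $f(\infty)$, and choose $u$ and the $z_j$ to be eigenvectors of $\mu_\ell$, with exponents $\ell\delta$ and $-\ell c_j$. Put
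\[
\nu(u)=\delta,\qquad\nu(z_j)=\lceil c_j\rceil-c_j .
\]
Then $\nu$ takes integer values on $\mu_\ell$-invariant monomials, and hence on $F$. So $\nu|_F$ is a positive integer multiple of the valuation of a divisor, and its log discrepancy is $d(f)$. Together with Theorem~\ref{thm1}, this gives
\[
\mld(o,X)\le d(f)\le N .
\]

If $\mld(o,X)>N-1$, then the integer $d(f)$ equals $N$. By Theorem~\ref{thm3}, $X\cong\C^N/G$, and $G$ contains no reflections because all $m(D)=1$. Suppose that $g\in G$ is non-trivial, and write its eigenvalues as $\exp(2\pi\sqrt{-1}\,\theta_j)$ with $0<\theta_j\le1$. The monomial valuation with weights $\theta_j$ is integral on invariants, so $\mld(o,X)\le\sum\theta_j$. The sums for $g$ and $g^{-1}$ add up to $N+\dim\operatorname{Fix}(g)\le2N-2$. Hence $\mld(o,X)\le N-1$, a contradiction. So $G$ is trivial.
\end{proof}

\subsection{Links of isolated singularities}

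The link of an isolated singularity carries a natural contact structure. McLean \cite[Theorem 1.1]{McL} proved the following about normal isolated $\Q$-Gorenstein singularities whose link has vanishing first Betti number: the condition $\mld\ge1$, and the value of $\mld$ when it holds, depend only on this contact structure. He deduced that Shokurov's conjecture implies a conjecture of Seidel, by which a normal isolated singularity with the contact link of a smooth point is smooth. We obtain the quasi-homogeneous case in all dimensions.

\begin{corollary}
Let $X$ be a cone which is smooth outside its vertex. If the link of $X$ is contactomorphic to the standard sphere $S^{2N-1}$, then $X\cong\C^N$.
\end{corollary}

\begin{proof}
The Gysin sequence of $X\setminus o\to\cY$ shows that $H^1(\cY,\Q)=0$ and that $H^2(\cY,\Q)$ is spanned by $c_1(\cL)$. So $K_\cY$ is $\Q$-linearly equivalent to a rational multiple of $\cL$, and $K_X$ is $\Q$-Cartier. By McLean's theorem $\mld(o,X)=N$, and Theorem~\ref{thm4} applies.
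\end{proof}

\begin{remark}
In \cite{LZ24} it is shown that the flat metric is the only asymptotically conical Ricci-flat K\"ahler metric on $\C^3$ whose cone at infinity has a smooth link. The restriction on the dimension comes from the use of Shokurov's conjecture for that cone. Theorem~\ref{thm4} supplies this case of the conjecture in every dimension.
\end{remark}

\subsection{Quadric cones}

We end with two examples which show that the hypotheses of our theorems are sharp. Let $Q$ be a non-degenerate quadratic form in $u=(u_1,\dots,u_{N-1})$, where $N\ge4$, and consider the singular cone
\[
X=\{Q(u)+zv=0\}\subset\C^{N+1}.
\]

\begin{example}
With the standard grading, $\cY$ is a smooth quadric. A line on it has indices $1,\dots,1,0$, so $d(f)=N-1=n$. Also $\mld(o,X)=N-1$. Thus the bounds in Theorems~\ref{thm3} and~\ref{thm4} cannot be lowered.
\end{example}

\begin{example}
Now put $\deg z=1$, $\deg u_i=2$ and $\deg v=3$. Fix $b\ne0$ with $Q(b)=0$, and consider the curves
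\[
u=a+tb,\qquad z=c,\qquad v=-Q(a+tb)/c,\qquad c\ne0 .
\]
They have degree $1/2$ and the same leading point $(b,0,0)$, and they cover a dense subset of $X$. So the indices of a generic one are positive. Here $-K_\cY\cdot f=N-1$ and $\age(g^{-1})=1$, so $d(f)=N$ and $0<e_i\le1$ for all $i$. Nevertheless, $X$ is not a quotient singularity, since it is singular and its link is simply connected. There is no conflict with Theorem~\ref{thm3}, because the curve $u=b$, $z=0$, $v=t$ has the smaller degree $1/3$. So the minimality of the degree in Condition 2 cannot be omitted, even when all the individual indices satisfy the bounds of Theorem~\ref{thm1}.
\end{example}

\end{document}
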